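# Survival of Contact Processes in Regenerative and Ergodic Environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the extinction probability of the one-dimensional contact process with site-dependent rates by the solution of a scalar monotone recursion driven by those rates. It follows that the process survives in every regenerative or stationary ergodic environment in which the mean of $\log[\delta(\lambda+\rho+\delta)/(\lambda\rho)]$ is negative. Liggett (1992) obtained survival under logarithmic conditions of this form for periodic environments and left the random case open. We also find the exact moment conditions for a phase transition in two models: the contact process with random recovery rates, and percolation on a randomly stretched square lattice.

## 1. Introduction

This paper proves a survival criterion for the contact process on the integers in a random environment. The criterion involves only a first logarithmic moment of the rates, and the rates at different sites need not be independent. We apply it to three problems in which the known sufficient conditions fall short of the expected ones.

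In the model, each site is infected or healthy. An infected site $x$ recovers at rate $\delta_x$ and infects $x+1$ at rate $\lambda_x$. An infected site $x+1$ infects $x$ at rate $\rho_x$. All rates are positive. They are drawn once and then held fixed, so an unfavourable site obstructs the infection at all times. The question is which laws of the environment allow the infection to survive.

Three approaches have been used for questions of this kind.

The first compares the extreme infected sites with random walks in a random environment. In this way Liggett (1991) proved extinction when the logarithms of the ratios of infection rates to recovery rates have negative means. This suggests that logarithmic moments should also govern survival.

The second is the renewal-measure method of Holley and Liggett (1978). Liggett (1992) applied it to mutually independent rates and proved survival when

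$$
\mathbf E\,\frac{\delta(\lambda+\rho+\delta)}{\lambda\rho}<1. \tag{1.1}
$$

Under the weaker condition

$$
\mathbf E\log\frac{\delta(\lambda+\rho+\delta)}{\lambda\rho}<0 \tag{1.2}
$$

he showed that the right edge of a semi-infinite infection is unbounded. He also proved survival in periodic environments under the analogue of (1.2) together with its mirror image. Whether (1.2) implies survival in a random environment was left open and, to our knowledge, has remained so.

The third consists of block and multiscale constructions, as in Bramson, Durrett and Schonmann (1991), Newman and Volchan (1996), Hoffman (2005) and Hilário, Sá, Sanchis and Teixeira (2023). These rely on independence in the environment and stop short of the borderline moment conditions. For the layered Ising model a logarithmic criterion comes from the exact solution (McCoy and Wu, 1968), but the contact process has no such solution.

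Our regenerative setting follows the treatment of monotone recursions by Foss, Shneer, Thomas and Worrall (2018). They keep the environment out of the state and require monotonicity in the state alone. They then observe the recursion once per regeneration cycle and obtain stability from a splitting condition on its top and bottom trajectories, in the tradition of Dubins and Freedman (1966).

Our proof also involves monotone recursions. One, on space-time paths, gives a correlation inequality. That inequality and its Markov chain proof are due to van den Berg, Häggström and Kahn (2006), and we include a proof of the version we need. The inequality lets us dominate the extinction probability by a scalar monotone recursion driven by the environment. The stability of that recursion is decided cycle by cycle. No moment of its solution is needed, which is why (1.1) can be replaced by (1.2). The new step is the reduction to the scalar recursion, Lemma 2.

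Section 2 states the main results, first for a fixed environment and then for a random one. Section 3 gives the three applications, and Section 4 concludes. The main proofs are in the Appendix.

## 2. The Main Model

Write $Z_x=(\delta_x,\lambda_x,\rho_x)$ and

$$
c_x=\frac{\delta_x(\lambda_x+\rho_x+\delta_{x+1})}{\lambda_x\rho_x}.
$$

We use $P$ for the law of the process in a given environment and $\mathbf E$ for expectation over the environment. The process *survives* if, with positive $P$-probability, some site is infected at every time. Intervals such as $[k,n]$ consist of integers.

The recursion that controls survival runs from right to left:

$$
X_x=c_x(1+X_{x+1}). \tag{2.1}
$$

It is increasing in the state. Its bottom trajectory, started from $X_N=0$, increases as $N\to\infty$ to

$$
X_x=\sum_{n\ge x}c_xc_{x+1}\cdots c_n .
$$

We call the recursion *stable* if this sum is finite.

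The environment is *regenerative* if there are random indices $1\le T_0<T_1<\cdots$ such that the cycles

$$
(T_n-T_{n-1},\,Z_{T_{n-1}},\dots,Z_{T_n-1}),\qquad n\ge1,
$$

are i.i.d. and $\mathbf E(T_1-T_0)<\infty$. We do not assume aperiodicity.

**Example 1.** An i.i.d. environment is regenerative with cycles of length one. A periodic environment is regenerative with deterministic cycles.

**Example 2.** Suppose $Z_x$ is a function of an irreducible, positive recurrent Markov chain on a countable space. The visits of the chain to a fixed state are regeneration times.

### 2.1. Fixed environment

The following bound holds for arbitrary positive rates.

**Theorem 1.** *Let $1\le m<N$, and start the contact process on $[1,N]$ with the sites $[1,m]$ infected. Then*

$$
P(N\text{ is never infected})\le\sum_{n=m}^{N-1}c_1c_2\cdots c_n. \tag{2.2}
$$

The proof has two ingredients. The first concerns a *layered graph*, with vertices $(x,t)$ for $1\le x\le N$ and $0\le t\le T$. Layer $t$ contains all the edges $(x,t-1)\to(x,t)$ and at most one edge of the form $(x,t-1)\to(x\pm1,t)$. Edges are open independently, each with its own probability in $[0,1]$. Put $\zeta_x=1$ if an open path leads from row $0$ to $(x,T)$, and $\zeta_x=0$ otherwise.

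**Lemma 1** (van den Berg, Häggström and Kahn). *Let $g$ be a decreasing function of $(\zeta_x)_{x<j}$, and let $h$ be a decreasing function of $(\zeta_x)_{x>j}$. Then*

$$
P(\zeta_j=1)\,E[gh;\,\zeta_j=1]\le E[g;\,\zeta_j=1]\;E[h;\,\zeta_j=1].
$$

Combined with stationarity, Lemma 1 gives a quadratic system of inequalities for the probabilities of healthy intervals. The second ingredient solves that system.

**Lemma 2.** *Let $\nu_1,\dots,\nu_N>0$ with $\nu_{N-1}\le\nu_N$. Let $A(k,j)$, for $1\le k\le j\le N$, and $B(j,n)$, for $1\le j\le n<N$, be non-negative numbers with*

$$
A(j,j)=1,\qquad B(j,j)=\nu_j,\qquad B(j,j+1)\ge\nu_j-\nu_{j+1}.
$$

*Suppose that, for $1\le k\le n<N$,*

$$
\lambda_n\nu_{n+1}A(k,n+1)+\rho_{k-1}B(k-1,n)\le\sum_{j=k}^n\delta_jA(k,j)B(j,n), \tag{2.3}
$$

*where the second term on the left is omitted if $k=1$. Then $A(1,n+1)\le c_1\cdots c_n$ for $1\le n<N$.*

### 2.2. Regenerative or ergodic environment

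The right side of (2.2) is at most $c_1\cdots c_{m-1}X_m$, the tail of the series for $X_1$. If (2.1) is stable, a large enough initial interval therefore reaches every site to its right with high probability.

**Theorem 2.** *Assume one of the following, where $\kappa=-\infty$ is allowed.*

*(a) The environment is regenerative, $\mathbf E\sum_{x=T_0}^{T_1-1}\log^+c_x<\infty$, and*

$$
\kappa:=\frac{1}{\mathbf E(T_1-T_0)}\,\mathbf E\sum_{x=T_0}^{T_1-1}\log c_x<0 .
$$

*(b) The environment is stationary and ergodic, $\mathbf E\log^+c_1<\infty$, and $\kappa:=\mathbf E\log c_1<0$.*

*Then, for almost every environment, recursion (2.1) is stable and the contact process on $\{1,2,\dots\}$ survives from every finite non-empty set. Moreover,*

$$
\limsup_{m\to\infty}\frac1m\log P\big(\text{the process started from }[1,m]\text{ dies out}\big)\le\kappa. \tag{2.4}
$$

*In case (b), the process on $\mathbb Z$ also survives and has a non-trivial upper invariant measure.*

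**Remark 1.** For a periodic environment, (a) says that the product of the $c_x$ over one period is less than one. By reflection, either of Liggett's two periodic conditions alone implies survival on $\mathbb Z$.

### 2.3. The case where the environment is Markov

In Example 2, $c_x$ is a function $c(y,y')$ of the states of the chain at $x$ and $x+1$. Let $q$ be the transition matrix and $\pi$ its stationary law. The expected number of transitions from $y$ to $y'$ in one cycle is $\pi(y)q(y,y')\,\mathbf E(T_1-T_0)$. Theorem 2(a) therefore gives the following.

**Corollary 1.** *If the series $\sum_{y,y'}\pi(y)q(y,y')\log c(y,y')$ has summable positive part and negative sum, then the process survives in almost every environment, whatever the initial state of the chain.*

### 2.4. Discussion

The state space of (2.1) is not compact, so the theorems of Foss et al. (2018) do not apply to it directly. We use their cycle decomposition together with the law of large numbers. Stability of affine recursions under a negative logarithmic mean is classical; see Brandt (1986).

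The constant in Theorem 2 is not the critical value. For $\delta_x=1$ and $\lambda_x=\rho_x=\lambda$, the theorem gives survival when $\lambda>1+\sqrt2$. In that case $\nu_n\le\nu_{n+1}$ in the proof of Theorem 1, and inequality (A.2) below recovers survival for $\lambda>2$, as in Holley and Liggett (1978). What is optimal is the order of the moment, as Sections 3.2 and 3.3 show.

Lemma 1 uses planarity, so the method is specific to nearest-neighbour interactions in one dimension. We make no claim about the speed of growth, which can be zero in a surviving process (Bramson, Durrett and Schonmann, 1991).

## 3. Applications

### 3.1. Liggett's logarithmic condition

Suppose that $(\delta_x)$, $(\lambda_x)$ and $(\rho_x)$ are mutually independent i.i.d. sequences. We read (1.2) as including integrability of the positive part of the logarithm.

**Corollary 2.** *Condition (1.2) implies survival in almost every environment.*

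*Proof.* Put $w=(\lambda_1+\rho_1+\delta_2)/(\lambda_1\rho_1)$. The ratio in (1.2) has the law of $\delta_2w$, while $c_1=\delta_1w$.

We have $\delta_2w\ge\max(\delta_2/\lambda_1,\delta_2/\rho_1)$. By independence, (1.2) then implies that $\log^+\delta_2$, $\log^+(1/\lambda_1)$ and $\log^+(1/\rho_1)$ are integrable. Hence so is $\log^+w$. Both $\mathbf E\log(\delta_2w)$ and $\mathbf E\log c_1$ equal $\mathbf E\log\delta_1+\mathbf E\log w$, and Theorem 2(b) applies. ∎

By Jensen's inequality, (1.1) implies (1.2). The converse fails badly: with constant infection rates, (1.1) is never satisfied if $\mathbf E\delta^2=\infty$.

### 3.2. Random recovery rates

Let $\lambda_x=\rho_x=\lambda$ be constant, and let $(\delta_x)_{x\in\mathbb Z}$ be stationary and ergodic. Let $\lambda_c$ be the infimum of the values of $\lambda$ for which the process on $\mathbb Z$, started from one site, survives in almost every environment.

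Newman and Volchan (1996) proved that $\lambda_c=0$ for bounded i.i.d. recovery rates such that $u\,\mathbf P(-\log\delta_0>u)\to\infty$. The exact condition is weaker.

**Corollary 3.** *Suppose that $M=\mathbf E\log\delta_0$ is defined in $[-\infty,\infty]$. Then $\lambda_c=0$ if and only if $M=-\infty$, and $\lambda_c=\infty$ if and only if $M=+\infty$.*

*Proof.* If $M<\infty$, then

$$
\kappa=M+\mathbf E\log(2\lambda+\delta_0)-2\log\lambda .
$$

This is negative for large $\lambda$, and for every $\lambda>0$ if $M=-\infty$. Theorem 2 gives survival in these cases.

It remains to show that $\lambda_c\ge e^M$, which is the extinction argument of Liggett (1991). The rightmost infected site stays weakly to the left of a walk that steps from $x$ to $x+1$ at rate $\lambda$ and to $x-1$ at rate $\delta_x$. If $\log\lambda<M$, this walk tends to $-\infty$, by the ergodic theorem and the transience criterion for birth-and-death chains. Likewise, the leftmost infected site stays weakly to the right of a walk that tends to $+\infty$. Once the two walks have crossed, no site is infected. ∎

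### 3.3. Percolation on a randomly stretched lattice

Let $\xi_1,\xi_2,\dots$ be positive random variables and let $0<p<1$. Consider the quadrant $\{(x,t):x\ge1,\ t\ge0\}$ of the square lattice. Given $(\xi_x)$, edges are open independently. Vertical edges are open with probability $p$. Horizontal edges between columns $x$ and $x+1$ are open with probability $p^{\xi_x}$.

For i.i.d. stretches, Hilário et al. (2023) proved percolation for $p$ near one when $\mathbf E\xi_1^{1+\varepsilon}<\infty$ for some $\varepsilon>0$. They proved its absence when $\mathbf E\xi_1=\infty$. Guedes and Lima weakened the sufficient condition to $\mathbf E[\xi_1e^{C\sqrt{\log\xi_1}};\,\xi_1\ge1]<\infty$ for a suitable constant $C$. Lemmas 1 and 2 close the remaining gap.

**Theorem 3.** *Let $(\xi_x)$ be stationary and ergodic with finite mean. If*

$$
2(1-p)<p^{\,1+2\mathbf E\xi_1}, \tag{3.1}
$$

*then in almost every environment the cluster of $(1,0)$ is infinite with positive probability. For i.i.d. stretches, percolation occurs for some $p<1$ if and only if $\mathbf E\xi_1<\infty$.*

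## 4. Conclusion

In one dimension, the contact process survives whenever an explicit monotone recursion, driven by the environment, is stable. Liggett's logarithmic condition is therefore sufficient for survival, and independence of the rates is unnecessary. The same recursion identifies the first moment as the exact condition for a phase transition on the i.i.d. stretched lattice. The critical values themselves remain unknown in both models.

## Appendix

### Proof of Lemma 1

We may assume $P(\zeta_j=1)>0$. Delete all edges that have probability zero.

*Order on paths.* Order the edges of a layer by the sum of the site coordinates of their two ends. Since a layer has at most one diagonal edge, this is a total order. Both ends of a smaller edge lie weakly to the left of the corresponding ends of a larger edge.

Order paths from row $0$ to row $T$ layer by layer. The layerwise maximum $\sigma\vee\gamma$ and minimum $\sigma\wedge\gamma$ of two paths are again paths. Let $\Gamma$ be the finite lattice of paths that end at $(j,T)$.

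For $\gamma\in\Gamma$ and a configuration $\omega$, let $\omega^\gamma$ be $\omega$ with the edges of $\gamma$ declared open. Let $R(\gamma,\omega)$ and $L(\gamma,\omega)$ be the largest and smallest paths of $\Gamma$ that are open in $\omega^\gamma$. Let $\zeta_x(\gamma,\omega)$ be the value of $\zeta_x$ in $\omega^\gamma$.

Suppose that $\gamma\le\gamma'$ and that a path $\sigma$ is open in $\omega^\gamma$. Each edge of $\sigma\vee\gamma'$ either belongs to $\gamma'$, or is an edge of $\sigma$ strictly to the right of $\gamma'$. In the second case it is not on $\gamma$, so it is open in $\omega$. Thus $\sigma\vee\gamma'$ is open in $\omega^{\gamma'}$. This observation and its mirror image give two facts.

1. The path $R(\gamma,\omega)$ and the variables $\zeta_x(\gamma,\omega)$, $x>j$, increase in $\gamma$ and in $\omega$. They depend on $\omega$ only through the edges strictly to the right of $\gamma$.
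2. The path $L(\gamma,\omega)$ increases in $\gamma$ and decreases in $\omega$. The variables $\zeta_x(\gamma,\omega)$, $x<j$, decrease in $\gamma$. All of these depend on $\omega$ only through the edges strictly to the left of $\gamma$.

*A monotone recursion.* Let $P^*=P(\,\cdot\mid\zeta_j=1)$, and let $\gamma^-$ and $\gamma^+$ be the smallest and largest open paths in $\Gamma$. The event $\{\gamma^-=\gamma\}$ depends only on the edges on or to the left of $\gamma$. Given these edges, those to the right of $\gamma$ keep their original product law. The mirror statement holds for $\gamma^+$.

Consequently the $P^*$-law of $\gamma^-$ is stationary for the recursion

$$
\gamma_{n+1}=L\big(R(\gamma_n,\omega_n),\,\omega_n'\big), \tag{A.1}
$$

where all the $\omega_n,\omega_n'$ are independent configurations with law $P$.

This recursion is monotone and satisfies a splitting condition. With a fixed positive probability every edge of $\omega_n$ is open. Then $R(\gamma_n,\omega_n)=\max\Gamma$ regardless of $\gamma_n$, and all trajectories merge. So, from any fixed $\gamma_0$, the law of $\gamma_n$ converges to the $P^*$-law of $\gamma^-$.

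*The inequality.* Let $G(\gamma)=E\,g(\zeta(\gamma,\omega))$. By fact 2, $G$ is increasing. Condition on $\gamma^+$ and the edges to its right, which determine $h$. This gives

$$
E^*[gh]=E^*[h\,G(\gamma^+)],\qquad E^*g=E^*G(\gamma^+).
$$

Conditioning next on $\gamma^-$, we obtain

$$
E^*[h\,G(\gamma^+)]=\lim_{n\to\infty}E\big[h(\zeta(\gamma_n,\omega_n))\;G(R(\gamma_n,\omega_n))\big].
$$

Regard both factors as functions of the independent edge variables of the $\omega_i$ and the $1-\omega_i'$. By facts 1 and 2, $\gamma_n$ is increasing in these variables. So the first factor is decreasing and the second is increasing.

Harris's (1960) inequality bounds the expectation of their product by the product of their expectations. These converge to $E^*h$ and $E^*G(\gamma^+)$ respectively. Hence $E^*[gh]\le E^*g\;E^*h$. ∎

### Proof of Lemma 2

We first show that

$$
\frac{\nu_n}{\nu_{n+1}}\le1+\frac{\delta_{n+1}}{\rho_n},\qquad 1\le n<N.
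$$

For $n+1=N$ this follows from $\nu_{N-1}\le\nu_N$. For $n+1<N$, take both indices in (2.3) equal to $n+1$ and drop the first term. This gives

$$
\rho_n(\nu_n-\nu_{n+1})\le\rho_nB(n,n+1)\le\delta_{n+1}\nu_{n+1}.
$$

Next define positive numbers $\beta_j$ and $f_j$ recursively by

$$
\beta_1=1,\qquad f_j=\sum_{k=1}^j\beta_kA(k,j),\qquad \beta_{j+1}=\frac{\delta_jf_j}{\rho_j}.
$$

Multiply (2.3) by $\beta_k$ and sum over $k=1,\dots,n$:

$$
\lambda_n\nu_{n+1}(f_{n+1}-\beta_{n+1})+\sum_{j=1}^{n-1}\beta_{j+1}\rho_jB(j,n)\le\sum_{j=1}^n\delta_jf_jB(j,n).
$$

By the choice of $\beta_{j+1}$, the terms with $j<n$ cancel. Since $B(n,n)=\nu_n$, what remains is

$$
f_{n+1}\le\delta_n\Big(\frac1{\rho_n}+\frac{\nu_n}{\lambda_n\nu_{n+1}}\Big)f_n. \tag{A.2}
$$

Inserting the bound on $\nu_n/\nu_{n+1}$ gives $f_{n+1}\le c_nf_n$. Finally, $f_1=1$ and $A(1,n+1)\le f_{n+1}$. ∎

### Proof of Theorem 1

Use the graphical construction with Poisson infection arrows and recovery marks. Remove the marks at $N$, which does not affect whether $N$ is reached.

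Reversing time and the arrows gives a process $\zeta$ on $[1,N]$ with the following rules:

- site $N$ is always infected;
- a site $x<N$ recovers at rate $\delta_x$;
- $x+1$ infects $x$ at rate $\lambda_x$, and $x$ infects $x+1$ at rate $\rho_x$.

Start $\zeta$ with all sites infected. The probability that it vanishes on $[1,m]$ at time $t$ equals the probability that the original process has died by time $t$ without reaching $N$. The law of $\zeta$ converges to the unique stationary law $\mu$ of this finite chain. Hence

$$
P(N\text{ is never infected})=\mu(\zeta=0\text{ on }[1,m]). \tag{A.3}
$$

The inequality of Lemma 1 holds for $\mu$. To see this, note that the generator of $\zeta$ is a finite sum of terms, each performing one recovery or one transmission at a constant rate $r$. Performing that operation with probability $\varepsilon r$ is one layer of a layered graph. Apply all the operations in a fixed order, and repeat $\lfloor t/\varepsilon\rfloor$ times. By the Lie product formula, the resulting law converges to that of $\zeta$ at time $t$ as $\varepsilon\to0$. The inequality passes to this limit, and then to the limit $t\to\infty$.

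Define

$$
\nu_j=\mu(\zeta_j=1)>0,\qquad A(k,j)=\mu\big(\zeta=0\text{ on }[k,j-1]\,\big|\,\zeta_j=1\big),
$$

$$
B(j,n)=\mu\big(\zeta_j=1,\ \zeta=0\text{ on }[j+1,n]\big).
$$

These satisfy the conditions of Lemma 2 that precede (2.3).

In equilibrium, the probability flows out of and into the event $\{\zeta=0\text{ on }[k,n]\}$ are equal:

$$
\lambda_n\nu_{n+1}A(k,n+1)+\rho_{k-1}B(k-1,n)=\sum_{j=k}^n\delta_j\,\mu\big(j\text{ is the only infected site in }[k,n]\big).
$$

The second term on the left is absent when $k=1$. By Lemma 1, the probability in the $j$th summand is at most $A(k,j)B(j,n)$. Thus (2.3) holds.

Decompose according to the first infected site and apply Lemma 2:

$$
\mu(\zeta=0\text{ on }[1,m])=\sum_{n=m}^{N-1}\nu_{n+1}A(1,n+1)\le\sum_{n=m}^{N-1}c_1\cdots c_n .
$$

Together with (A.3), this proves (2.2). ∎

### Proof of Theorem 2

We claim that, almost surely,

$$
\limsup_{n\to\infty}\frac1n\sum_{x=1}^n\log c_x\le\kappa. \tag{A.4}
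$$

In case (b) this is the ergodic theorem.

In case (a), let $S_i$ be the sum of $\log c_x$ over the $i$th cycle. It depends only on cycles $i$ and $i+1$. The $S_i$ with even $i$ are therefore i.i.d., as are those with odd $i$, and the strong law applies to both subsequences. Also $T_i/i\to\mathbf E(T_1-T_0)$. The sum of $\log^+c_x$ over the $i$th cycle is $o(i)$, because these sums are identically distributed and integrable. This controls the last, incomplete cycle and proves (A.4).

By (A.4), $X_1<\infty$, and the tails $r_m=\sum_{n\ge m}c_1\cdots c_n$ satisfy $\limsup m^{-1}\log r_m\le\kappa$.

The process on the half-line dominates the process on each $[1,N]$. By Theorem 1, when started from $[1,m]$ it reaches every $N$ with probability at least $1-r_m$.

In both cases $\sum_x1/\lambda_x=\infty$ almost surely. The time needed to reach $N$ dominates a sum of independent exponential variables with rates $\lambda_m,\dots,\lambda_{N-1}$, so it tends to infinity with $N$. Reaching every $N$ therefore implies survival, which proves (2.4).

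Choose $m$ with $r_m<1$. From any finite non-empty set, all of $[1,m]$ is infected at time one with positive probability. Survival from that set follows.

In case (b), the process on $\mathbb Z$ dominates the process on the half-line. Its dual is obtained by exchanging $\lambda_x$ and $\rho_x$, which leaves $c_x$ unchanged, so the dual survives too. The upper invariant measure gives the event "site $1$ is infected" the probability that the dual survives from site $1$, and this is positive. ∎

### Proof of Theorem 3

Fix the environment and $N$. Put $d=1-p$ and $a_x=p^{\xi_x}$.

*A stationary chain.* Let $\zeta^{(t)}_x=1$ if $(x,t)$ is joined to column $N$ by an open path that stays in columns $1,\dots,N$ and never moves down. The law $\mu$ of $\zeta^{(t)}$ does not depend on $t$. The configuration $\zeta^{(0)}$ arises from $\zeta^{(1)}$ in two steps.

- *Thinning.* Each occupied site other than $N$ is deleted independently with probability $d$. Call the result $\zeta'$.
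- *Spreading.* The occupied sites of $\zeta'$ spread along the open horizontal edges of row $0$.

Iterating these steps from the fully occupied configuration gives laws that converge to $\mu$. This is because, almost surely, some row has all its upward edges closed in columns $1,\dots,N-1$.

Thinning is one layer of a layered graph. Spreading has the same law as a sweep of independent arrows $1\to2,\dots,N-1\to N$, followed by a sweep $N\to N-1,\dots,2\to1$. Here each arrow between $x$ and $x+1$ is open with probability $a_x$.

To check this, explore each vacant interval of $\zeta'$ from its occupied left neighbour, if there is one, up to the first closed edge. Then explore what remains from the right. The two explorations use different edges, so they have the same joint law in both descriptions.

Hence the inequality of Lemma 1 holds for $\mu$.

*Verification of (2.3).* Define $\nu_j$ and $B(j,n)$ from $\mu$ as in the proof of Theorem 1, and put

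$$
A(k,j)=P\big(\zeta'=0\text{ on }[k,j-1]\,\big|\,\zeta^{(1)}_j=1\big).
$$

The conditions of Lemma 2 that precede (2.3) are again satisfied. For $1\le k\le n<N$, let $H=\{\zeta'=0\text{ on }[k,n]\}$ and

$$
D=P(H)-\mu(\zeta=0\text{ on }[k,n]).
$$

We estimate $D$ in two ways.

First, $D$ is the probability that $H$ occurs although $\zeta^{(1)}$ does not vanish on $[k,n]$. Decompose according to the rightmost occupied site $j$ of $\zeta^{(1)}$ in $[k,n]$. Apply Lemma 1 with $g=\prod_{x=k}^{j-1}d^{\,\zeta_x}$, and with $h$ the indicator that $\zeta$ vanishes on $[j+1,n]$. This gives

$$
D\le\sum_{j=k}^n d\,A(k,j)B(j,n). \tag{A.5}
$$

Second, $D$ is the probability that $H$ occurs and $\zeta^{(0)}$ does not vanish on $[k,n]$. Define two events in row $0$:

- $F_R$: site $n$ is joined by open horizontal edges to an occupied site of $\zeta'$ in $[n+1,N]$.
- $F_L$: site $k-1$ is occupied in $\zeta'$, or is joined by open horizontal edges to an occupied site on its left. For $k=1$ this event is empty.

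The edge between $k-1$ and $k$ is independent of $H\cap F_R^c\cap F_L$. Therefore, for $k>1$,

$$
D=P(H\cap F_R)+a_{k-1}P(H\cap F_R^c\cap F_L),
$$

$$
B(k-1,n)=(1-a_{k-1})\,P(H\cap F_R^c\cap F_L).
$$

For $k=1$ we simply have $D=P(H\cap F_R)$. In both cases

$$
P(H\cap F_R)\ge a_nP(H,\ \zeta'_{n+1}=1)\ge p\,a_n\,\nu_{n+1}A(k,n+1).
$$

It follows that

$$
D\ge p\,a_n\,\nu_{n+1}A(k,n+1)+a_{k-1}B(k-1,n), \tag{A.6}
$$

with the last term omitted when $k=1$.

Inequalities (A.5) and (A.6) give (2.3) with $\delta_x=d$, $\lambda_x=pa_x$ and $\rho_x=a_x$. For these values,

$$
c_x=\frac{d\,(pa_x+a_x+d)}{pa_x^2}\le2(1-p)\,p^{-1-2\xi_x}.
$$

*Percolation.* Since $\zeta^{(0)}\ge\zeta'$, decomposing according to the first occupied site of $\zeta'$ and applying Lemma 2 gives

$$
\mu(\zeta=0\text{ on }[1,m])\le\sum_{n=m}^{N-1}A(1,n+1)\le\sum_{n\ge m}c_1\cdots c_n .
$$

Under (3.1), the ergodic theorem shows that the series converges almost surely. Choose $m$ so that its tail is less than one. Then, with positive probability, the set $[1,m]\times\{0\}$ is joined to every column $N$. By Harris's inequality, the cluster of $(1,0)$ is infinite with positive probability. If $\mathbf E\xi_1<\infty$, then (3.1) holds for all $p$ close to one.

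*Infinite mean.* This direction is due to Hilário et al. (2023), and we include it for completeness. Let the $\xi_x$ be i.i.d. with infinite mean, and choose $K$ with $p^K<d/2$. By the Borel–Cantelli lemma, $\xi_n\ge Kn$ for infinitely many $n$. For such an $n$, put $\ell=\lceil nd^{-n}\rceil$.

With probability at least $1-(\ell+1)p^{Kn}$, all edges between columns $n$ and $n+1$ in rows $0,\dots,\ell$ are closed. With probability at least $1-e^{-n}$, there is a $t<\ell$ such that all vertical edges between rows $t$ and $t+1$ in columns $1,\dots,n$ are closed.

Together these two events make the cluster of $(1,0)$ finite. Both probabilities tend to one along the chosen sequence of $n$, so the cluster is finite almost surely. ∎

## References

van den Berg, J., Häggström, O., Kahn, J., 2006. Proof of a conjecture of N. Konno for the 1D contact process. In: *Dynamics & Stochastics*, IMS Lecture Notes Monograph Series 48, 16–23.

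Bramson, M., Durrett, R., Schonmann, R. H., 1991. The contact process in a random environment. *Annals of Probability* 19, 960–983.

Brandt, A., 1986. The stochastic equation $Y_{n+1}=A_nY_n+B_n$ with stationary coefficients. *Advances in Applied Probability* 18, 211–220.

Dubins, L. E., Freedman, D. A., 1966. Invariant probabilities for certain Markov processes. *Annals of Mathematical Statistics* 37, 837–848.

Foss, S., Shneer, V., Thomas, J. P., Worrall, T., 2018. Stochastic stability of monotone economies in regenerative environments. *Journal of Economic Theory* 173, 334–360.

Guedes, I., Lima, P. C. Phase transition on a randomly horizontally stretched square lattice. arXiv preprint.

Harris, T. E., 1960. A lower bound for the critical probability in a certain percolation process. *Proceedings of the Cambridge Philosophical Society* 56, 13–20.

Hilário, M. R., Sá, M., Sanchis, R., Teixeira, A., 2023. Phase transition for percolation on a randomly stretched square lattice. *Annals of Applied Probability* 33.

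Hoffman, C., 2005. Phase transition in dependent percolation. *Communications in Mathematical Physics* 254, 1–22.

Holley, R., Liggett, T. M., 1978. The survival of contact processes. *Annals of Probability* 6, 198–206.

Liggett, T. M., 1991. Spatially inhomogeneous contact processes. In: *Spatial Stochastic Processes*, Birkhäuser, 105–140.

Liggett, T. M., 1992. The survival of one-dimensional contact processes in random environments. *Annals of Probability* 20, 696–723.

McCoy, B. M., Wu, T. T., 1968. Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics. *Physical Review* 176, 631–643.

Newman, C. M., Volchan, S. B., 1996. Persistent survival of one-dimensional contact processes in random environments. *Annals of Probability* 24, 411–421.
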